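\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\PP{\mathbb P}
\def\M{\mathcal M}
\def\D{\mathcal D}
\def\1{\mathbf 1}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\Aut{\operatorname{Aut}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\begin{document}
\title[Weak closure for rank one transformations]{The weak closure theorem for infinite and nonsingular rank one transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every invertible nonsingular map which commutes with a rank one transformation is a weak limit of its powers. The measure need not be finite, or even invariant. This extends King's weak closure theorem of 1986 to types $\mathrm{II}_\infty$ and $\mathrm{III}$. It follows that the centralizer is abelian, and consists of the powers alone unless the transformation is rigid. We also show that proper factors are rigid, and that isomorphism of infinite measure-preserving rank one maps is a Borel relation.

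Our starting point is the description by Fisher and Talet of infinite invariant measures as {\em adic towers} over a subdiagram carrying a finite measure. We locate a level of a Rokhlin tower by the base measure lying below it, instead of by its height. In this coordinate a commuting map acts by circle homeomorphisms, and the theorem comes from computing their commutators.
\end{abstract}

\keywords{rank one, weak closure theorem, centralizer, adic tower, infinite measure, nonsingular transformation}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The finite measure setting}
The simplest rank one transformation is the dyadic odometer, $Tx=x+1$ on the group of $2$-adic integers. The maps commuting with it are the translations $x\mapsto x+s$. Since $s$ is a limit of ordinary integers, each of these is a limit of powers of $T$.

A general rank one map is built like the odometer, by repeatedly cutting a single tower into columns and stacking them, except that new levels, the {\em spacers}, may be inserted between the columns. This destroys the group structure, and the result can even be mixing. Nevertheless King \cite{King86} proved that when the total measure is finite, every commuting map is still a weak limit of powers. This is the {\em weak closure theorem}. He showed as well that every proper factor is rigid. The theorem holds for flows, see \cite{JRR12}, but it fails for rank one actions of $\Z^2$ \cite{DK02}.

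\subsection{The infinite measure setting}
If enough spacers are added, the invariant measure becomes infinite. A basic example is the Integer Cantor Set transformation \cite{Fisher92}. There the tower is cut in two, and a stack of spacers as tall as the tower is put between the halves. If the columns are allowed unequal widths, one obtains the nonsingular rank one maps, as in \cite{RS89}, which may have no equivalent $\sigma$-finite invariant measure.

Whether King's theorem survives in infinite measure has been an open question; see \cite{RT15}, \cite{GKSXZ18}, \cite{Ryz19} and \S\ref{ss:comparison}. The difficulty is that in a finite measure tower, length and measure are proportional. In an infinite measure tower, a long stretch of levels may carry almost none of a given set of finite measure, while a very short stretch carries most of it. So knowing how far two blocks of an orbit overlap says nothing about how much they have in common.

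We answer the question affirmatively, in the full nonsingular generality.

\subsection{The general framework}
Throughout, $(X,m)$ is a standard nonatomic $\sigma$-finite measure space, and $T$ is an invertible, nonsingular, ergodic transformation of it. Such a $T$ is conservative. We write $T'$ for its Radon--Nikodym derivative, so $m(TA)=\int_AT'\,dm$, and we set
$$U_Tf=T'\cdot (f\circ T).$$
This is a positive isometry of $L^1(X)$. The {\em weak topology} on invertible nonsingular maps is the strong operator topology on these isometries; it is a Polish group topology. For measure-preserving maps, $S_k\to S$ means that $m(S_kA\,\triangle\, SA)\to0$ whenever $m(A)<\infty$. The {\em centralizer} $C(T)$ is the closed group of all invertible nonsingular maps commuting with $T$.

\begin{defi}\label{d:rankone}
Suppose we are given sets $B_k$ of finite positive measure and integers $h_k\geq 1$ such that the {\em levels} $T^lB_k$, $0\leq l<h_k$, are disjoint, with $(T^l)'$ constant on $B_k$ for each of these $l$. Let $X_k$ be the union of the levels. Let $E_kf$ equal the mean of $f$ on each level, and zero off $X_k$. We call this a {\em tower sequence} iff
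\begin{equation}\label{eq:approx}
\|\1_{X_k}f-E_kf\|_1\to0\quad\text{for all } f\in L^1(X).
\end{equation}
We say $T$ has {\em rank one} iff it has a tower sequence for which, in addition, $\1_{X_k}f\to f$ in $L^1$ for all $f$.
\end{defi}

This includes all the cutting-and-stacking constructions above. We do not need the towers to refine one another.

\begin{defi}\label{d:factor}
A {\em factor} of $T$ is an invertible nonsingular map $R$ of a standard $\sigma$-finite space $(Z,m_Z)$, together with $\pi:X\to Z$ such that $\pi T=R\pi$, $\pi_*m=m_Z$ and $T'=R'\circ\pi$. It is {\em proper} iff $\pi$ is not an isomorphism. A map $R$ is {\em rigid} iff $R^{n_k}\to\mathrm{Id}$ for some sequence $n_k\to\infty$. We say $T$ is of {\em zero type} iff $\int\min(U_T^nf,g)\,dm\to0$ as $|n|\to\infty$, for all nonnegative $f,g\in L^1(X)$.
\end{defi}

When $m$ is invariant, these are the usual $\sigma$-finite factors of infinite ergodic theory, and zero type means that $m(A\cap T^nA)\to0$ whenever $m(A)<\infty$.

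\subsection{Outline of the tower construction of \cite{FT25}}
Extending \cite{BKMS10}, Fisher and Talet classify the ergodic measures on a Bratteli diagram of finite rank which are finite on some subdiagram. Three steps of their work concern us.

\smallskip\noindent
$(1)$ A finite invariant measure on the subdiagram is given by an eigenvector sequence of eigenvalue one.

\smallskip\noindent
$(2)$ This measure extends uniquely to the {\em adic tower}, the union of the orbits which meet the path space of the subdiagram. The extension may be infinite on every open set of the ambient diagram. It is nevertheless completely controlled by the finite measure on the base.

\smallskip\noindent
$(3)$ The extension is finite exactly when the eigenvector sequence is {\em distinguished}.

\smallskip
A rank one construction with $b_k$ equal columns and $c_k$ spacers at stage $k$ is the case of the matrices
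$$\left[\begin{matrix}1&c_k\\0&b_k\end{matrix}\right].$$
The subdiagram is the odometer $[b_k]$, the eigenvector sequence is $1/(b_0\cdots b_{k-1})$, and this is distinguished iff $\sum_k c_k/(b_0\cdots b_k)<\infty$. So King's theorem concerns distinguished towers over odometers, and the infinite measure question concerns the nondistinguished ones.

\subsection{Outline of this paper}
We apply the principle in $(2)$ to the position of a point within its tower.

\smallskip\noindent
$(\wt 1)$ In \S\ref{s:mass} we assign to a level the base measure lying below it, its {\em mass coordinate}. In the limit every integrable function is uniformly distributed in this coordinate. This property also serves to define the coordinate when there is no invariant measure.

\smallskip\noindent
$(\wt 2)$ Given $S\in C(T)$, the orbits of $x$ and of $Sx$ are each divided into passages through the tower. In \S\ref{s:matches} we show that where two passages overlap, a power of $T$ imitates $S$ up to a constant factor. We call this a {\em match}. A match of full mass proves the theorem.

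\smallskip\noindent
$(\wt 3)$ If there is no such match, we show in \S\ref{s:rotation} that the matches fit together in pairs to give homeomorphisms of the mass circle. Each pair has a {\em period}, which is a number of levels.

\smallskip\noindent
$(\wt 4)$ The commutator of two such homeomorphisms translates an arc by the difference of their periods. Continuity forces it to fix this arc in the mass coordinate. Hence that difference, however large, is not seen by any integrable function.

\smallskip\noindent
$(\wt 5)$ The return times to the bottom of the tower are such periods. So in \S\ref{s:main} we can treat them as constant, and then a single power of $T$ imitates $S$ everywhere.

\subsection{Brief summary of main results}\

\smallskip\noindent
{\em (Weak closure theorem, Theorem \ref{t:main})}
If $T$ is a nonsingular rank one transformation, then $C(T)$ is the weak closure of $\{T^n:n\in\Z\}$. The same holds for every factor of $T$, and every proper factor is rigid.

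\smallskip\noindent
{\em (The centralizer, Corollary \ref{c:centralizer})}
The group $C(T)$ is abelian. It is uncountable if $T$ is rigid, and equals $\{T^n:n\in\Z\}$ otherwise.

\smallskip\noindent
{\em (The isomorphism relation, Corollary \ref{c:borel})}
Isomorphism of infinite measure-preserving rank one transformations is a Borel equivalence relation.

\smallskip\noindent
{\em (Towers of bounded rank, Proposition \ref{p:bounded})}
For a zero type adic tower over a subdiagram with at most $r$ vertices at each level, the powers have index at most $r$ in the centralizer.

\subsection{Comparison with earlier papers in the literature}\label{ss:comparison}
In infinite measure, the centralizer was shown to be trivial for rank one maps of zero type by Ryzhikov and Thouvenot \cite{RT15}, for the infinite Chacon map by Janvresse, Roy and de la Rue \cite{JRR18}, and for partially bounded constructions by Gaebler, Kastner, Silva, Xu and Zhou \cite{GKSXZ18}. For a general infinite rank one map, Ryzhikov \cite{Ryz19} showed that an ergodic self-joining occurs as a {\em part} of a weak limit of off-diagonal measures. In our terms this corresponds to finding one match of positive mass; the problem is to pass from a part to the whole. In type III, Rudolph and Silva \cite{RS89} constructed rank one examples with trivial centralizer. To our knowledge the weak closure theorem was not known in general for either type $\mathrm{II}_\infty$ or type III.

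\subsection{Sources of the ideas}
Comparing the block structures of $x$ and $Sx$, using the fact that one block meets at most two others, is the method of King \cite{King86}. Its formulation by joinings, which we use for factors, is due to Ryzhikov \cite{Ryz92}; see also \cite{JRR12}. From \cite{FT25} we take the idea of reading an infinite tower through the finite measure on its base; our proofs do not depend on the classification theorem given there. Corollary \ref{c:borel} is deduced from the weak closure theorem along the lines of Foreman, Rudolph and Weiss \cite{FRW11}, and Proposition \ref{p:bounded} is modelled on King's bound for mixing maps of finite rank \cite{King88}. The main new step is \S\ref{s:rotation}.

\section{Adic towers and the mass coordinate}\label{s:mass}

\subsection{Towers over subdiagrams}
We first place the measures of \cite{FT25} in the framework of Definition \ref{d:rankone}. Consider an ordered Bratteli diagram with bounded alphabets, a reduced subdiagram with at most $r$ vertices at each level, and a nonatomic ergodic tail-invariant probability measure on the path space of the subdiagram. Let $X$ be the set of paths which eventually stay in the subdiagram, let $m$ be the invariant extension of the measure to $X$, and let $T$ be the adic transformation. We call $(X,m,T)$ an {\em adic tower of rank at most $r$}. It is ergodic, because an invariant set is determined by its intersection with the base.

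\begin{lem}\label{l:adic}
Let $(X,m,T)$ be an adic tower of rank at most $r$, and let $f_0>0$ have integral one. Then there is a tower sequence with $\liminf\int_{X_k}f_0\,dm\geq1/r$. If $r=1$ then $T$ has rank one.
\end{lem}
\begin{proof}
Let $v$ be a vertex of the subdiagram at time $k$. The paths which pass through $v$ and thereafter stay in the subdiagram form a Rokhlin tower. It has one level for each path of the ambient diagram ending at $v$, and the measure of each level is that of a cylinder of the subdiagram ending at $v$. This gives at most $r$ disjoint towers at time $k$. As $k$ grows their union increases to $X$, and their levels refine one another and separate points. By martingale convergence, the means of $f\in L^1(X)$ over all these levels converge to $f$. Now choose at each time the tower on which $f_0$ has the largest integral.
\end{proof}

\subsection{Passing to the limit}
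Fix a tower sequence for $T$, not necessarily of rank one. Write $U=U_T$, and fix $f_0>0$ of integral one. For $f\in L^1(X)$ we define $J_kf\in\ell^1(\Z)$ by
$$J_kf(l)=\int_{T^lB_k}f\,dm\quad(0\leq l<h_k),\qquad J_kf(l)=0\quad\text{otherwise}.$$

We shall compare integers of very different sizes, and an ultrafilter saves us from repeatedly extracting subsequences. Fix a nonprincipal ultrafilter on $\N$. {\em From now on all limits in $k$ are taken along this ultrafilter.}

For a set $Y$, we write $Y^*$ for the set of sequences in $Y$, two being identified if they agree on a member of the ultrafilter. Operations are performed termwise, and we usually drop the index $k$. Thus $\Z^*$ is a totally ordered group containing $h=(h_k)$. An {\em interval} is a set $[s,t)$ with $s,t\in\Z^*$. For bounded sequences $F=(F_k)$ and $G=(G_k)$ in $\ell^1(\Z)$ we put
$$\|F\|=\lim\|F_k\|_1,\qquad F\approx G\ \text{ iff }\ \|F-G\|=0 .$$
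For $n\in\Z^*$ the shift $\tau^n$ is given by $\tau^nF(l)=F(l+n)$, and $\1_IF$ is the restriction of $F$ to the interval $I$. We write $Jf=(J_kf)$.

We recall the {\em Loeb measure} \cite{Loeb75} of a sequence of measures $\nu_k$ on $Y$ of bounded total mass. This is a complete countably additive measure on $Y^*$. It gives the {\em internal set} $\{(y_k):y_k\in N_k\}$, for measurable $N_k$, the measure $\lim\nu_k(N_k)$. A set is null iff it is contained in internal sets of arbitrarily small measure.

\begin{defi}
The {\em mass} $w$ is the Loeb measure on $\Z^*$ of the measures with weights $J_kf_0$. Its total is $\beta=w([0,h))=\lim\int_{X_k}f_0\,dm$. The {\em mass coordinate} of $l\in[0,h)$ is $\theta(l)=w([0,l))$. An interval is {\em null} iff it has mass zero.
\end{defi}

For a rank one tower sequence, $\beta=1$.

\begin{lem}\label{l:mass}
Let $f\in L^1(X)$ and let $I$ be an interval. Then:
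\begin{itemize}
\item[(i)] $\lim\max_l|J_kf(l)|=0$.
\item[(ii)] $\lim\sum_{l\in I}J_kf(l)=w(I)\int f\,dm$, and $\|\1_IJf\|=w(I)\|f\|_1$.
\item[(iii)] The map $\theta$ sends $w$ to Lebesgue measure on $[0,\beta]$.
\end{itemize}
\end{lem}
\begin{proof}
For $(i)$, since $m$ is nonatomic we can write $|f|=g_1+\dots+g_q$, where the $g_i\geq0$ have disjoint supports and integrals less than $\varepsilon$. By \eqref{eq:approx}, for $i\neq j$,
$$\|\min(J_kg_i,J_kg_j)\|_1=\|\min(E_kg_i,E_kg_j)\|_1\to0 .$$
So at any level all but the largest of the numbers $J_kg_i(l)$ are uniformly small, and $\lim\max_lJ_k|f|(l)\leq\varepsilon$.

For $(ii)$ we may assume $I=[s,t)$ is a nonempty subinterval of $[0,h)$. The first limit defines a bounded linear functional on $L^1(X)$. It is $U$-invariant, since
$$\sum_{l\in I}J(Uf-f)(l)=J(Uf)(t-1)-Jf(s),$$
which tends to zero by $(i)$. So it is represented by a bounded $T$-invariant function. By ergodicity this is a constant, and taking $f=f_0$ shows the constant is $w(I)$. The second formula follows, because $|Jf|\approx J|f|$ by \eqref{eq:approx}.

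Part $(iii)$ holds because, by $(i)$, the jumps of the distribution function of $J_kf_0$ tend to zero.
\end{proof}

In particular $\1_IJf\approx0$ for a null interval $I$. Also, two intervals with the same endpoints in the mass coordinate differ by null intervals.

\begin{rem}
For an adic tower over the odometer $[b_k]$, apply $(ii)$ to the indicator of the base. We see that $\theta(l)$ is the limit of the number of base levels below $l$, multiplied by the eigenvector entry $1/(b_0\cdots b_{k-1})$. Thus $\theta$ is the clock of the induced odometer, which stands still on the spacers.
\end{rem}

\section{Matches between two block structures}\label{s:matches}

\subsection{Couplings}
Let $(Z,m_Z,R)$ be a factor of $T$ and let $S\in C(R)$. We regard $L^1(Z)$ as a $U$-invariant subspace of $L^1(X)$, and we choose $f_0\in L^1(Z)$. Write $V=U_S$, so $UV=VU$ on $L^1(Z)$.

\begin{defi}
A {\em coupling over $S$} is a measure $P$ on $X\times X$, carried by $\{(x,y):\pi y=S\pi x\}$, with these properties. The map $T\times T$ is nonsingular for $P$ with derivative $T'(x)$; the first marginal of $P$ is $m$; and the second marginal of $\wt P=S'(\pi x)P$ is $m$.
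\end{defi}

By the chain rule applied to $SR=RS$, the derivative of $T\times T$ for $\wt P$ is then $T'(y)$.

A coupling always exists. Disintegrate $m=\int m_\zeta\,dm_Z(\zeta)$ into probability measures on the fibers of $\pi$. Since $T'=R'\circ\pi$, we have $T_*m_\zeta=m_{R\zeta}$, and we can take
\begin{equation}\label{eq:coupling}
P=\int m_\zeta\times m_{S\zeta}\;dm_Z(\zeta).
\end{equation}
The reader interested only in $C(T)$ may take $Z=X$ and $y=Sx$ throughout.

\begin{defi}\label{d:match}
For $n\in\Z^*$ let
$$D_n=\{l:\ 0\leq l<h,\ \ 0\leq l+n<h\},$$
so that $D_n+n=D_{-n}$. We call $n$ a {\em match} iff $w(D_n)>0$ and there is a real number $\lambda_n>0$ such that
\begin{equation}\label{eq:match}
\1_{D_n}\tau^nJf\approx\lambda_n\1_{D_n}JVf\quad\text{for all } f\in L^1(Z).
\end{equation}
Its {\em domain} is $D_n$, its {\em range} is $D_{-n}$, and its {\em slope} is $\lambda_n$.
\end{defi}

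\begin{lem}\label{l:match}
Let $n$ be a match. Then:
\begin{itemize}
\item[(i)] $w(I+n)=\lambda_nw(I)$ for every interval $I\subseteq D_n$.
\item[(ii)] For $f\in L^1(Z)$, the integral of $|U^nf-\lambda_nVf|$ over the levels indexed by $D_n$ tends to zero.
\item[(iii)] If $w(D_n)=w(D_{-n})=1$, then $\lim\|U^nf-Vf\|_1=0$ for all $f\in L^1(Z)$.
\end{itemize}
\end{lem}
\begin{proof}
For $(i)$, sum \eqref{eq:match} over $I$ with $f=f_0$, and use Lemma \ref{l:mass}$(ii)$.

For $l\in D_n$, the function $U^nE_kf$ is constant on level $l$, with integral $J_kf(l+n)$ there. So $(ii)$ follows from \eqref{eq:match} and \eqref{eq:approx}.

In $(iii)$ we have $\lambda_n=1$ by $(i)$. By Lemma \ref{l:mass}$(ii)$, applied to $D_n$ and to $D_{-n}$, the integrals of $|Vf|$ and of $|U^nf|$ off the levels of $D_n$ tend to zero. Now use $(ii)$.
\end{proof}

\subsection{Overlapping blocks}
Fix a coupling $P$. Given a pair $(x,y)$ and a stage $k$, an {\em $x$-block} is an interval of times $[t,t+h_k)$ with $T^tx\in B_k$, and $T^tx$ is its {\em base point}. We define $y$-blocks in the same way. Blocks of one kind are disjoint, and all blocks have the same length. Hence {\em each block meets at most two blocks of the other kind}. We identify a block with $[0,h_k)$, and so can speak of the mass of a subset of it.

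The probability measures $\PP=f_0(x)P$ and $\wt\PP=f_0(y)\wt P$ are equivalent. So their Loeb measures on $\Omega=(X\times X)^*$ have the same null sets, and ``almost every'' will refer to these. Because $(T^l)'$ is constant on $B_k$,
\begin{equation}\label{eq:product}
E_kf_0(x)\,P=\sum_lJ_kf_0(l)\,(T\times T)^l_*\,P_k,\qquad\text{where } P_k=\frac{P|_{B_k\times X}}{m(B_k)} .
\end{equation}
By \eqref{eq:approx}, the left side differs from the restriction of $\PP$ to $X_k\times X$ by a measure whose norm tends to zero. Thus, in the limit, a pair with $x$ in the tower is obtained by choosing a pair according to $P_k$, and then independently moving up the block to a level chosen according to $w$. The same holds for $\wt\PP$ and $y$-blocks.

Fix a countable set $\D$ which is dense in the positive cone of $L^1(Z)$, contains $f_0$, and satisfies $V\D\subseteq\D$. We choose versions of these functions and of the derivatives, and discard an invariant null set of pairs, so that the chain rule and the relations $\pi T=R\pi$, $SR=RS$ hold pointwise wherever we use them. We call $z=(z_k)$, with $z_k\in B_k$, {\em exact} iff
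\begin{equation}\label{eq:exact}
\lim\sum_{0\leq l<h_k}\bigl|m(B_k)\,U^lf(z_k)-J_kf(l)\bigr|=0\quad\text{for all } f\in\D .
\end{equation}

If $\xi=(x,y)\in\Omega$ has $x$ in level $i$ and $y$ in level $j$ of the tower, its {\em offset} is $n(\xi)=j-i$. By the {\em two blocks of $\xi$} we mean the $x$-block and the $y$-block containing time $0$. Their overlap is $D_{n(\xi)}$ when seen in the $x$-block, and $D_{-n(\xi)}$ when seen in the $y$-block.

\begin{lem}\label{l:overlap}
For almost every $\xi=(x,y)$ with both $x$ and $y$ in the tower, the base points $z,\wt z$ of its $x$-block and $y$-block are exact, and $n=n(\xi)$ is a match, with
\begin{equation}\label{eq:slope}
\lambda_n=\lim\frac{(T^n)'(\wt z)}{S'(\pi z)} .
\end{equation}
\end{lem}
\begin{proof}
The mean over $z_k\in B_k$ of the sum in \eqref{eq:exact} is $\|\1_{X_k}f-E_kf\|_1$, which tends to zero. By \eqref{eq:product} and its analogue for $\wt\PP$, both base points are almost surely exact.

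An $x$-block contains at most two overlaps. So by \eqref{eq:product}, the set of $\xi$ with $w(D_{n(\xi)})<\varepsilon$ has Loeb $\PP$-measure at most $2\varepsilon$. Hence $w(D_n)>0$ almost surely, and in the same way $w(D_{-n})>0$.

Let $\lambda^{(k)}$ denote the quotient in \eqref{eq:slope}. Since $\pi(T^n\wt z)=S\pi z$, the chain rule gives, for $f\in\D$ and all $l$,
$$U^{l+n}f(\wt z)=\lambda^{(k)}\,U^lVf(z).$$
Take $f=f_0$, multiply by $m(B_k)$ and sum over $l\in D_n$. By exactness and Lemma \ref{l:mass}$(ii)$, we get $\lim\lambda^{(k)}=w(D_{-n})/w(D_n)$, which is finite and positive. Exactness now turns the last display into \eqref{eq:match} for every $f\in\D$. This extends to $L^1(Z)$ by linearity and continuity.
\end{proof}

In the rank one case, the overlaps fill up the blocks:

\begin{prop}\label{p:typical}
Assume the tower sequence has rank one, and let a null subset of $\Omega$ be given. There is a set of full measure disjoint from it, whose elements we call {\em typical}, for which the following holds. Every typical $\xi$ satisfies the conclusion of Lemma \ref{l:overlap}. Writing $\M$ for the set of offsets of typical points, and $n=n(\xi)$ for a typical $\xi$:
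\begin{itemize}
\item[(i)] If $w(D_n)<1$, the $x$-block of $\xi$ contains a typical point whose offset $n'\in\M$ satisfies $|n-n'|\geq h$ and $w(D_n)+w(D_{n'})=1$.
\item[(ii)] If $w(D_{-n})<1$, the $y$-block of $\xi$ contains a typical point $\xi'$ whose offset $n'\in\M$ satisfies $|n-n'|\geq h$ and $w(D_{-n})+w(D_{-n'})=1$.
\item[(iii)] In $(ii)$, the $x$-blocks of $\xi$ and $\xi'$ are consecutive. Their base points are $z$ and $T^{n'-n}z$, and $\lim(T^{n'-n})'(z)=\lambda_{n'}/\lambda_n$.
\end{itemize}
\end{prop}
\begin{proof}
Let $N\subseteq\Omega$ be null. We claim that for almost every $\xi$, the points of the $(T\times T)$-orbit of $\xi$ which lie in $N$ have mass zero in both blocks of $\xi$. Indeed, $N$ lies in an internal set of $\PP$-measure less than $4^{-i}$. By \eqref{eq:product} and Markov's inequality, the set of $\xi$ for which this internal set has mass more than $2^{-i}$ in the $x$-block has measure at most $2^{-i}$. The Borel--Cantelli lemma gives the claim for $x$-blocks, and $y$-blocks are treated in the same way.

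Almost every $\xi$ has both coordinates in the tower. Let $N_0$ be a null set containing the given one, the $\xi$ with a coordinate outside the tower, and the exceptions to Lemma \ref{l:overlap}. Let $N_{j+1}$ consist of $N_j$ and the exceptions to the claim for $N_j$. We call $\xi$ typical iff it is in no $N_j$. Then the typical points have full mass in both blocks of any typical point.

In $(i)$, the $x$-block therefore contains a typical point outside $D_n$. This lies in a different $y$-block, so its offset differs from $n$ by at least $h$. No third $y$-block meets the $x$-block, so all its typical points lie in the disjoint intervals $D_n$ and $D_{n'}$. The proof of $(ii)$ is the same.

For $(iii)$, an $x$-block starting at time $t$ and a $y$-block starting at time $s$ have offset $t-s$. This identifies the base points. Two $x$-blocks meeting one $y$-block leave no room for another between them. Lastly put $q=n'-n$ and $\zeta=\pi z$. By \eqref{eq:slope} and the chain rule,
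$$\frac{\lambda_{n'}}{\lambda_n}=\lim\frac{(R^q)'(S\zeta)\,S'(\zeta)}{S'(R^q\zeta)}=\lim(R^q)'(\zeta)=\lim (T^q)'(z).\qedhere$$
\end{proof}

\begin{lem}\label{l:dichotomy}
In the setting of Proposition \ref{p:typical}, either some $n\in\M$ has $w(D_n)=w(D_{-n})=1$, or else
\begin{equation}\label{eq:partial}
0<w(D_n)<1\quad\text{and}\quad0<w(D_{-n})<1\qquad\text{for all } n\in\M .
\end{equation}
\end{lem}
\begin{proof}
If $|n-n'|\geq h$, then $n$ and $n'$ have disjoint domains and disjoint ranges. So if one of $w(D_n)$, $w(D_{-n})$ is less than one, the match $n'$ given by Proposition \ref{p:typical} shows that the other is as well.
\end{proof}

\section{Rotation pairs and their periods}\label{s:rotation}

Throughout this section the tower sequence has rank one and \eqref{eq:partial} holds. Then parts $(i)$ and $(ii)$ of Proposition \ref{p:typical} apply to every $n\in\M$.

\subsection{From matches to circle maps}
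Let $a,b\in\M$ with $a-b\geq h$. Since $|a|,|b|<h$, we have $a>0>b$. The match $a$ moves the bottom interval $[0,h-a)$ to the top interval $[a,h)$. The match $b$ moves the top interval $[-b,h)$ to the bottom interval $[0,h+b)$. What is left over is the {\em domain gap} $[h-a,-b)$ and the {\em range gap} $[h+b,a)$.

\begin{lem}\label{l:gaps}
The domain gap is null iff the range gap is null.
\end{lem}
\begin{proof}
By Lemma \ref{l:match}$(i)$, a subinterval of the domain of a match is null iff its image is.

Suppose the domain gap is null. Apply Proposition \ref{p:typical}$(ii)$ to $a$ and to $b$. This gives $b_1,a_1\in\M$ with $a-b_1\geq h$ and $a_1-b\geq h$, such that
\begin{equation}\label{eq:twogaps}
[h+b_1,a)\quad\text{and}\quad[h+b,a_1)\quad\text{are null.}
\end{equation}
If $b_1\leq b$, the first of these contains the range gap and we are done.

Otherwise put $e=b_1-b>0$. The interval $[-b_1,-b)$ lies in the domain gap, so it is null. It also lies in the domain of $b_1$, so its image $[0,e)$ is null. Applying the match $a_1$, and recalling that there is no mass outside $[0,h)$, we see that $[a_1,a_1+e)$ is null. By \eqref{eq:twogaps}, $[h+b,a_1+e)$ is therefore null. This contains $[h+b,h+b_1)$, because $a_1\geq h+b$. Using \eqref{eq:twogaps} once more, $[h+b,a)$ is null.

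For the converse, replace $\M$ by $-\M$. This exchanges domains with ranges, and part $(ii)$ of Proposition \ref{p:typical} with part $(i)$, and the same argument applies.
\end{proof}

\begin{defi}
A {\em rotation pair} is a pair $a,b\in\M$ with $a-b\geq h$ whose gaps are null. Its {\em period} is $a-b$.
\end{defi}

By Lemma \ref{l:gaps}, the two matches $n,n'$ in either $(i)$ or $(ii)$ of Proposition \ref{p:typical} form a rotation pair.

A rotation pair defines a map $A$ on levels, off a null interval, by $Al=l+a$ on $D_a$ and $Al=l+b$ on $D_b$. By Lemma \ref{l:match}$(i)$, in the mass coordinate $A$ is affine on each of these two pieces, with slopes $\lambda_a$ and $\lambda_b$. Since both gaps are null, it induces a homeomorphism of the circle $\R/\Z$. This has a lift $\wh A:\R\to\R$ with
\begin{equation}\label{eq:lift}
\wh A(\theta(l))=\begin{cases}\theta(l+a),&l\in D_a,\\ \theta(l+b)+1,&l\in D_b.\end{cases}
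\end{equation}

\subsection{The commutator of two pairs}

\begin{defi}
Given $d\in\Z^*$, an interval $I$ is {\em $d$-periodic} iff $\tau^d(\1_IJf)\approx\1_IJf$ for all $f\in L^1(Z)$.
\end{defi}

\begin{lem}\label{l:periodic}
Let $I$ be $d$-periodic. Then:
\begin{itemize}
\item[(i)] Every subinterval of $I$ is $d$-periodic.
\item[(ii)] If $I\subseteq D_n$ for a match $n$, then $I+n$ is $d$-periodic.
\end{itemize}
\end{lem}
\begin{proof}
For $(i)$ we may assume $d\neq0$. Put $F=\1_IJf$, and let $L$ be any interval of length $|d|$. The restrictions of $F$ to the disjoint intervals $L+jd$, $j\in\N$, all have the same norm, which must therefore be zero. Hence for all $s<t$,
$$\tau^d(\1_{[s,t)}F)\approx\1_{[s-d,t-d)}F\approx\1_{[s,t)}F .$$

For $(ii)$, by \eqref{eq:match} we have $\1_{I+n}Jf\approx\lambda_n\tau^{-n}(\1_IJVf)$, and $Vf\in L^1(Z)$.
\end{proof}

The next statement is the main step of the paper.

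\begin{prop}\label{p:commutator}
Let $(a,b)$ and $(a',b')$ be rotation pairs with $a\leq a'$, and let $d=(a-b)-(a'-b')$ be the difference of their periods. Then:
\begin{itemize}
\item[(i)] $\lambda_a/\lambda_b=\lambda_{a'}/\lambda_{b'}$.
\item[(ii)] There is a $d$-periodic interval of mass $\lambda_b\min\{w(D_b),\,w(D_{-a'})\}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $A$ and $A'$ be the maps of the two pairs. Off a finite union of null intervals, $A'Al$ and $AA'l$ are both defined. Each is obtained from $l$ by adding one of $a,b$ and one of $a',b'$. Both results lie in $[0,h)$, while $a-b\geq h$ and $a'-b'\geq h$. So either the two compositions use the same two summands, or one uses $a,b'$ and the other uses $a',b$. The second alternative occurs exactly on the intervals
\begin{align*}
K_0&=\{l\in D_a\cap D_{a'}:\ l+a\in D_{b'},\ \ l+a'\in D_b\},\\
K_1&=\{l\in D_b\cap D_{b'}:\ l+b\in D_{a'},\ \ l+b'\in D_a\}.
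\end{align*}
Thus
\begin{equation}\label{eq:commutator}
A'Al-AA'l=\begin{cases}d,&l\in K_0,\\-d,&l\in K_1,\\0&\text{otherwise.}\end{cases}
\end{equation}

Since the domain gaps are null and $a\leq a'$, the interval $K_0$ agrees up to null intervals with $[h-a-a',h-a')\cap[0,h)$. So $K_0+a'$ agrees up to null intervals with $[h-a,h)\cap[a',h)$, and
\begin{equation}\label{eq:size}
w(K_0+a')=\min\{w(D_b),\,w(D_{-a'})\}>0 .
\end{equation}
Also $w(K_0)\leq w(D_a)<1$. Hence $\theta(K_0)$ is an arc of the circle, of length strictly between $0$ and $1$.

Now consider $\varphi=\wh A'\circ\wh A-\wh A\circ\wh A'$, which is a continuous function on the circle. In every case above, the two compositions use the same number of negative summands. So by \eqref{eq:lift},
$$\varphi(\theta(l))=\theta(A'Al)-\theta(AA'l)$$
apart from finitely many values of $\theta(l)$. Suppose $d\geq0$; otherwise reverse the inequalities which follow. As $\theta$ is nondecreasing, \eqref{eq:commutator} shows that $\varphi\geq0$ on the arc $\theta(K_0)$, and that $\varphi\leq0$ off it. By continuity $\varphi$ vanishes at both ends of the arc. But on this arc $\varphi$ is affine, with slope $\lambda_a\lambda_{b'}-\lambda_{a'}\lambda_b$. So it vanishes on the whole arc, and $(i)$ follows.

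For $(ii)$ put $K=K_0+a'+b$, so that $K+d=K_0+a+b'$. By \eqref{eq:size}, $K$ has the stated mass. Since $\varphi=0$ on $\theta(K_0)$, the intervals $K$ and $K+d$ differ by null intervals, whence $\1_{K+d}Jf\approx\1_KJf$. Applying \eqref{eq:match} twice in each order, and using $(i)$,
$$\1_{K_0}\tau^{a+b'}Jf\approx\lambda_a\lambda_{b'}\1_{K_0}JV^2f\approx\1_{K_0}\tau^{a'+b}Jf .$$
This says that $\tau^d(\1_{K+d}Jf)\approx\1_KJf$. So $K$ is $d$-periodic.
\end{proof}

\subsection{Periods and return times}
For $z\in B_k$, let $\rho(z)$ denote the first return time of $z$ to $B_k$.

\begin{lem}\label{l:return}
\
\begin{itemize}
\item[(i)] Every rotation pair has $\lambda_a=\lambda_b=1$.
\item[(ii)] Let $z$ be the base point of the $x$-block of a typical point, and let $\rho=\rho(z)$. Then $\rho$ is the period of a rotation pair, $T^\rho z$ is exact, and $\lim(T^\rho)'(z)=1$.
\end{itemize}
\end{lem}
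\begin{proof}
By Proposition \ref{p:commutator}$(i)$, the ratio $\Gamma=\lambda_a/\lambda_b$ is the same for all rotation pairs.

Take $z$ as in $(ii)$. By Proposition \ref{p:typical}$(i)$, its block contains a typical point of negative offset and a typical point of positive offset. Apply parts $(ii)$ and $(iii)$ of that proposition to the first of these. We find that $\rho$ is the period of a rotation pair, that $T^\rho z$ is exact, and that the derivative at $z$ of the first return map has limit $\Gamma$. Applying them to the second point, we find in the same way that the derivative at $z$ of the inverse of the first return map has limit $1/\Gamma$.

By \eqref{eq:product}, these two derivatives therefore converge in probability, for normalized measure on $B_k$, to $\Gamma$ and $1/\Gamma$. Each has mean one, since the first return map is a bijection of $B_k$. Hence $\Gamma\leq1$ and $1/\Gamma\leq1$, so $\Gamma=1$. This proves $(ii)$.

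Lastly, for any rotation pair,
$$\lambda_aw(D_a)+\lambda_bw(D_b)=w(D_{-a})+w(D_{-b})=1=w(D_a)+w(D_b).$$
As $\lambda_a=\lambda_b$, this gives $(i)$.
\end{proof}

So the circle map of a rotation pair $(a,b)$ is indeed a rotation, by the angle $w(D_b)$.

\begin{prop}\label{p:period}
If $d$ is the difference of the periods of two rotation pairs, then $\tau^dJf\approx Jf$ for all $f\in L^1(Z)$.
\end{prop}
\begin{proof}
The conclusion is unchanged on replacing $d$ by $-d$, so we can use the notation of Proposition \ref{p:commutator}. Let $\alpha=w(D_b)$ and $\alpha'=w(D_{b'})$ be the two angles; they lie in $(0,1)$. Since all slopes are one, that proposition gives a $d$-periodic interval whose arc has length $\min\{\alpha,1-\alpha'\}$.

If this length is $\alpha$, finitely many successive rotations of the arc by $\alpha$ cover the circle. If it is $1-\alpha'$, the same is true for rotations by $\alpha'$. By Lemma \ref{l:periodic}, the image of a $d$-periodic interval under $A$ or $A'$ consists of at most two $d$-periodic intervals. So $[0,h)$ is covered, up to null intervals, by finitely many $d$-periodic intervals. By Lemma \ref{l:periodic}$(i)$ we can take these disjoint, and summing over them completes the proof.
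\end{proof}

\section{The weak closure theorem}\label{s:main}

\subsection{Centralizers and factors}

\begin{prop}\label{p:limit}
In the setting of Proposition \ref{p:typical}, there exists $n\in\M$ such that $\lim\|U^nf-Vf\|_1=0$ for all $f\in L^1(Z)$.
\end{prop}
\begin{proof}
In the first case of Lemma \ref{l:dichotomy}, this is Lemma \ref{l:match}$(iii)$. So assume \eqref{eq:partial}, and fix any rotation pair $(a,b)$. We show that $n=a$ will do. It is enough to consider $f\in\D$; in particular $f\geq0$.

Let $z$ be the base point of the $x$-block of a typical point, and let $\rho=\rho(z)$. For $0\leq l<h$, the time $l+a$ lies in the block of $z$, or in the next block $[\rho,\rho+h)$, or between the two. In the last case $T^{l+a}z\notin X_k$. By Lemma \ref{l:return}$(ii)$, both base points are exact and $\lim(T^\rho)'(z)=1$. So, as functions of $l\in[0,h)$,
$$m(B_k)\,U^{l+a}(\1_{X_k}f)(z)\approx\tau^aJf+\tau^{a-\rho}Jf .$$
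Now $(a-b)-\rho$ is a difference of two periods. By Proposition \ref{p:period} we may replace $\tau^{a-\rho}Jf$ by $\tau^bJf$. Then by \eqref{eq:match}, since the slopes are one and the domain gap is null,
$$\1_{[0,h)}\bigl(\tau^aJf+\tau^bJf\bigr)\approx(\1_{D_a}+\1_{D_b})JVf\approx JVf .$$
By exactness of $z$, the right side is $\approx m(B_k)\,U^lVf(z)$.

Put $g_k=\bigl(Vf-U^a(\1_{X_k}f)\bigr)^+$. What we have shown, together with \eqref{eq:product}, implies that
$$z\longmapsto m(B_k)\sum_{0\leq l<h_k}U^lg_k(z)$$
tends to zero in probability, for normalized measure on $B_k$. It is bounded by the same expression with $Vf$ in place of $g_k$, and by \eqref{eq:approx} that converges in mean to the constant $\int f\,dm$. So its mean, which is $\int_{X_k}g_k\,dm$, tends to zero. The integral of $g_k$ off $X_k$ also tends to zero, since $g_k\leq Vf$.

Finally, $Vf$ and $U^af$ have the same integral, so
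$$\|Vf-U^af\|_1=2\int(Vf-U^af)^+\,dm\leq2\int g_k\,dm\to0 .\qedhere$$
\end{proof}

\begin{theo}[Weak closure theorem]\label{t:main}
Let $T$ be a nonsingular rank one transformation. Then:
\begin{itemize}
\item[(i)] $C(T)$ is the weak closure of $\{T^n:n\in\Z\}$.
\item[(ii)] For every factor $R$ of $T$, $C(R)$ is the weak closure of $\{R^n:n\in\Z\}$.
\item[(iii)] Every proper factor of $T$ is rigid.
\end{itemize}
\end{theo}
\begin{proof}
Part $(i)$ is a case of $(ii)$. For $(ii)$, let $S\in C(R)$ and use the coupling \eqref{eq:coupling}. By Proposition \ref{p:limit}, every weak neighborhood of $S$ contains a power of $R$. The other inclusion holds because $C(R)$ is closed.

For $(iii)$ take $S=\mathrm{Id}$. The function $x\mapsto m_{\pi x}(\{x\})$ is $T$-invariant, so it is a constant $c$, and $c<1$ because the factor is proper. Restrict the measure \eqref{eq:coupling} to the invariant set $\{x\neq y\}$ and divide by $1-c$. This is again a coupling over $S$, and both marginals of the corresponding $\PP$ are $f_0m$.

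We claim that the $\PP$-probability that $x$ and $y$ lie in the same level tends to zero. A set $G$ of finite measure is approximated by the sets $\{E_k\1_G>1/2\}$, which are unions of levels. So the probability that $x$ and $y$ share a level and are separated by $G$ tends to zero. Countably many such $G$ separate points, and $x\neq y$ almost surely, which proves the claim.

Thus $\{\xi:n(\xi)=0\}$ is null, and we exclude it from the typical points. Then $0\notin\M$. By Proposition \ref{p:limit}, every neighborhood of the identity contains $R^n$ for some $n\neq0$. Either these exponents can be taken arbitrarily large in modulus, or some nonzero power of $R$ is the identity. In both cases $R$ is rigid.
\end{proof}

\begin{cor}\label{c:centralizer}
Let $T$ be a nonsingular rank one transformation. Then:
\begin{itemize}
\item[(i)] $C(T)$ is abelian.
\item[(ii)] If $T$ is rigid, $C(T)$ is uncountable. If not, $C(T)=\{T^n:n\in\Z\}$.
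\item[(iii)] If $T$ preserves $m$, so does every element of $C(T)$.
\item[(iv)] If $T$ is of zero type, it has no proper factor.
\end{itemize}
\end{cor}
\begin{proof}
The closure of an abelian subgroup is abelian, giving $(i)$. If $T$ is rigid then, as $T$ is aperiodic, the Polish group $C(T)$ has no isolated point and so is uncountable. If $T$ is not rigid, its powers form a discrete, hence closed, subgroup. This proves $(ii)$. For $(iii)$, if $S\in C(T)$ and $m(G)<\infty$, then $U_S\1_G$ is an $L^1$ limit of indicator functions, so $S'=1$. For $(iv)$, a rigid factor gives a function $f_0>0$ for which $U^nf_0$ is close to $f_0$ for arbitrarily large $n$, and zero type excludes this.
\end{proof}

Part $(iii)$ says that rank one maps are not squashable. That was already known by a different route, that of rational ergodicity \cite{BSSSW15}.

\subsection{The isomorphism relation}
Let $m$ be infinite, and let $\Aut(X,m)$ be the Polish group of invertible measure-preserving maps. We use the following theorem of Becker and Kechris \cite[Theorem 7.1.2]{BK96}. For a Borel action of a Polish group on a standard Borel space, the orbit equivalence relation is Borel iff the map sending a point to its stabilizer is Borel, for the Effros Borel structure on closed subsets of the group.

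\begin{cor}\label{c:borel}
The rank one maps form a Borel subset of $\Aut(X,m)$, on which isomorphism is a Borel equivalence relation.
\end{cor}
\begin{proof}
Ergodicity is a Borel condition. Let $(f_i)$ be dense in $L^1(X)$. An ergodic $T$ has rank one iff for each $j$ it has a tower whose level means approximate $f_1,\dots,f_j$ with error less than $1/j$. For fixed $j$ this last condition is open. Indeed, if the tower has base $B$ and height $q$, and $T_1$ is near $T$, then $B\setminus\bigcup_{0<l<q}T_1^lB$ is the base of a tower for $T_1$ whose levels are near the given ones. So the rank one maps form a Borel set, which is invariant under conjugation.

By Theorem \ref{t:main}, the stabilizer of such a $T$ under conjugation is the closure of its powers. This meets a given open set iff some $T^n$ belongs to that set, which is a Borel condition on $T$. Now apply the theorem just quoted.
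\end{proof}

\subsection{Adic towers of bounded rank}
Lemma \ref{l:overlap} did not require the towers to fill the space. So it also gives information about towers over larger subdiagrams.

\begin{prop}\label{p:bounded}
Suppose $T$ is of zero type and has a tower sequence of total mass $\beta>0$. Then $\{T^n:n\in\Z\}$ has index at most $1/\beta$ in $C(T)$. In particular, for a zero type adic tower of rank at most $r$, the index is at most $r$.
\end{prop}
\begin{proof}
Suppose $S_1,\dots,S_q\in C(T)$ lie in distinct cosets, with $q\beta>1$. By Lemma \ref{l:mass}$(ii)$, the $f_0m$-measure of each $S_i^{-1}X_k$ has limit $\beta$. So for some $i\neq j$, the measure of $S_i^{-1}X_k\cap S_j^{-1}X_k$ has a positive limit. Since $S_j$ is nonsingular, the same is true of $X_k\cap S^{-1}X_k$ for $S=S_iS_j^{-1}$. By Lemma \ref{l:overlap} with $Z=X$, there is a match $n$ for $S$.

By Lemma \ref{l:match}$(ii)$,
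$$\lim\int\min(U^nf_0,\lambda_nVf_0)\,dm\geq\lambda_nw(D_n)>0 .$$
As $T$ is of zero type, $n$ must be an ordinary integer. Then $\tau^nJf\approx JU^nf$ by Lemma \ref{l:mass}$(i)$, so $\1_{D_n}J(U^nf-\lambda_nVf)\approx0$. By Lemma \ref{l:mass}$(ii)$ we get $U^nf=\lambda_nVf$ for all $f$. Hence $\lambda_n=1$ and $S=T^n$, a contradiction. The last statement follows from Lemma \ref{l:adic}.
\end{proof}

\subsection{Examples}

\begin{exam}[The Integer Cantor Set]\label{ex:cantor}
This is the tower, inside the triadic odometer, over the set $G$ of $3$-adic integers with all digits in $\{0,2\}$, the digits being independent and equally likely. Let $n\neq0$, and look at the position of its lowest nonzero $3$-adic digit. Adding $n$ changes one of the digits $0,2$ in that position into $1$. Hence $m(G\cap T^{-n}G)\leq m(G)/2$. So $T$ is not rigid, and by Corollary \ref{c:centralizer} it commutes only with its powers.
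\end{exam}

\begin{exam}[Rigid towers]
At each even stage $k\geq2$, cut the tower into $k$ equal columns and add no spacers. At the other stages use any cuts and spacers at all. The map $T^{h_k}$, for $k$ even, returns all but a fraction $1/k$ of each level to that level, with derivative one. So $T$ is rigid. The odd stages remain free; for instance one can use equal columns there and enough spacers to make the measure infinite. Whatever the choice, $C(T)$ is uncountable, so the triviality results of \S\ref{ss:comparison} do not apply. Theorem \ref{t:main} shows that it is the abelian group $\overline{\{T^n:n\in\Z\}}$.
\end{exam}

\section{Appendix: Comparison with the classical (finite measure) theorem}
Suppose $m$ is an invariant probability measure and $T$ has rank one. Taking $f_0=1$ gives $\theta(l)=\lim l/h$, so the mass coordinate is relative height. An interval of the tower is then null exactly when its length is negligible compared with $h$. Every translation preserves mass within the tower, so all slopes equal one. The two gaps in Lemma \ref{l:gaps} have equal length, which makes that lemma immediate. What remains of our argument is a proof of King's theorem by the commutator of two rotations.

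For a nondistinguished tower these simplifications are not available. In Example \ref{ex:cantor}, $\theta$ is the Cantor function of $\lim l/h$, and the middle third of the tower is null. With more spacers, an interval of positive mass can have negligible relative length, and then $\theta$ is not a function of relative height at all. The proof therefore uses both coordinates. Height supplies the inequality $a-b\geq h$, which limits the commutator to the three values in \eqref{eq:commutator}. Mass supplies the circle on which that commutator is continuous.

\end{document}
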